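# Optimal and nearly optimal restricted isometry bounds for partial random circulant matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convolve a vector of length $n$ with a subgaussian random sequence and keep an arbitrary fixed set of $m$ outputs. We prove that this map has the restricted isometry property of order $s$ once
$$m\gtrsim s\log n+s\log s\,(\log\log s)^2 .$$
The previous bound, due to Krahmer, Mendelson and Rauhut, was $s\log^2s\log^2n$. For $s\le n^{1/(\log\log n)^2}$ our bound is $O(s\log n)$, which is optimal among all matrices. The theorem holds on every finite abelian group, and we show that in this generality a term $s\log s\log\log s$ is necessary.

## 1. Introduction

Throughout, $\log t$ means $\max(1,\ln t)$. Let $G$ be an abelian group of order $n$, and fix $\Omega\subset G$ with $|\Omega|=m$. For $\xi\in\mathbb R^G$ define $\Phi_\xi:\mathbb R^G\to\mathbb R^\Omega$ by
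$$(\Phi_\xi x)_\omega=m^{-1/2}\sum_{a\in G}\xi_{\omega-a}x_a .$$
For $G=\mathbb Z_n$ and random $\xi$, this is a *partial random circulant matrix*. Its restricted isometry constant is
$$\delta_s(\xi)=\sup\big\{\big|\|\Phi_\xi x\|_2^2-1\big| : \|x\|_2=1,\ |\operatorname{supp}x|\le s\big\}.$$

For $s\ge2$, every matrix with $\delta_s\le1/2$ has at least $cs\log(n/s)$ rows, and matrices with independent Gaussian entries attain this order [FR]. The question is whether random convolutions, which can be applied by the FFT, do as well.

### Previous results

At fixed distortion, the following numbers of rows were known to suffice.

| Reference | Rows | Set $\Omega$ |
|---|---|---|
| Haupt, Bajwa, Raz, Nowak [HBRN] | $s^2\log n$ | consecutive |
| Rauhut, Romberg, Tropp [RRT] | $(s\log n)^{3/2}+s\log^2s\log^2n$ | arbitrary |
| Krahmer, Mendelson, Rauhut [KMR] | $s\log^2s\log^2n$ | arbitrary |
| Huang, Pang, Xu [HPX], for bounded $\xi$ | $s\log^2s\log n$ | random |

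For random $\Omega$ and $s\lesssim\sqrt{n/\log n}$, Mendelson, Rauhut and Ward [MRW] obtained uniform $\ell_1$-recovery from $O(s\log(n/s))$ rows, without a restricted isometry estimate.

Burstein, Iosevich and Krause [BIK] recently proved the bound $s\log s\log(n/s)$ for randomly sampled Fourier and Hadamard matrices. Their proof uses the random selection of rows. Here $\Omega$ is fixed and the rows are dependent.

### New results

**Theorem 1.** Let the $\xi_a$ be independent, with mean $0$, variance $1$ and $\mathbb P(|\xi_a|>t)\le2e^{-t^2/\kappa^2}$. There are $C,c>0$, depending only on $\kappa$, such that the following holds for all $G$, $\Omega$, $s\geq 1$ and $0<\delta<1$. If
$$m\ge C\delta^{-2}s\Big[\log n+\log(s/\delta)\,\log^2(\delta^{-1}\log s)\Big],\tag{1}$$
then $\delta_s(\xi)\le\delta$ with probability at least $1-e^{-c\delta^2m/s}$.

At fixed small distortion, this settles the question for $2\le s\le n^{1/(\log\log n)^2}$: the required number of rows is $\Theta(s\log n)$, for every choice of $\Omega$. For all $s$, $O(s\log n(\log\log n)^2)$ rows suffice. The same bounds hold for $m\times N$ random Toeplitz matrices with $m\le N$, since these are column submatrices of $\Phi_\xi$ with $G=\mathbb Z_{2N}$.

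The second term in (1) cannot be deleted.

**Theorem 2.** There is an absolute constant $C$ with the following property. Let $\Omega$ be a subgroup of $G=\mathbb F_2^d$, and let $\xi$ be standard Gaussian. If $s\ge Cm/(\log m\log\log m)$, then $\mathbb P(\delta_s(\xi)\ge1)\to1$ as $m\to\infty$.

Thus, as a bound valid for all abelian groups, (1) at fixed distortion is sharp up to one factor $\log\log s$ in its second term. We do not close this gap. Nor do we decide whether $O(s\log n)$ rows suffice on $\mathbb Z_n$ when $s$ is a power of $n$.

### Method and credit

Our argument has parallels with the strategy of Temlyakov [T]. He combines a weak greedy algorithm in a Hilbert norm, $L_2$ sampling discretization, and a Nikol'skii inequality for sparse sums, and thereby controls the error in a stronger norm. We use loosely analogous ingredients to construct a chaining. Our stronger norm is the operator norm of a restricted convolution, and the passage to it from Hilbert norms (Lemma 6) is the main new step.

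Charging greedy steps at all scales to one entropy potential is the idea of [BIK], and is related to Talagrand's growth functionals. A related use of Gaussian tests and an entropy potential appears in [BMM]. We also use Maurey's empirical method, matrix multiplicative weights [AK], and the Rademacher–Menshov bisection argument.

## 2. Preliminaries

Put
$$\sigma=\sqrt s,\qquad \ell=3\lceil\log n\rceil,\qquad K=\ell^{14},\qquad L=\log m\,\log(m/s).$$
In Sections 2–6 we assume $m\ge s\ell$, so that
$$\log\log s\le\log\ell\le\log(m/s)\le\log m\le\ell .$$
In these sections $C$ denotes absolute constants, and $\|\cdot\|$ is the operator norm of a matrix. We write $\mathbb R^A$ for the vectors supported on $A$. The convex set
$$\mathcal B=\{u\in\mathbb R^G:\|u\|_1\le\sigma,\ \|u\|_2\le1\}$$
contains all $s$-sparse unit vectors.

### Restricted convolutions

Define $T_u:\mathbb R^G\to\mathbb R^\Omega$ by $(T_uh)_\omega=\sum_au_ah_{\omega-a}$, so that $\Phi_hu=m^{-1/2}T_uh$. Write
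$$T_a=T_{e_a},\qquad W_u=T_uT_u^*,\qquad \|u\|_\Omega=\|T_u\|\le\|u\|_1 .$$
Let $\Gamma=\Omega\cup(-\Omega)$ and $M(u)=\max_c\|u1_{\Gamma+c}\|_1$.

We have $T_aT_a^*=I$, and $T_a^*T_a$ is the coordinate projection onto $\Omega-a$. Hence
$$\sum_a|u_a|T_a^*T_a\preceq M(u)I,\qquad \sum_a|u_a|T_{-a}^*T_{-a}\preceq M(u)I.\tag{2}$$
The rows of $T_u$ have $\ell_1$-norm $\|u\|_1$, and its columns have $\ell_1$-norm at most $M(u)$. Schur's test gives
$$\|u\|_\Omega^2\le\|u\|_1M(u).\tag{3}$$
Put $\check u_a=u_{-a}$. Since convolutions commute,
$$T_uT_v^*=T_{\check v}T_{\check u}^*,\qquad\text{and in particular}\qquad\|\check v\|_\Omega=\|v\|_\Omega.\tag{4}$$

**Lemma 3 (discretization).** If $|A|\le2m^2$, there is a set $\mathcal T\subset[-1,1]^G$ with $|\mathcal T|\le40m^6$ such that
$$\max_{\phi\in\mathcal T}\langle\phi,u\rangle\ge\tfrac12\|u\|_\Omega\qquad\text{for all }u\in\mathbb R^A.$$

*Proof.* Let $S=\Omega\cup(\Omega-A)$, so $|S|\le3m^3$. The Hermitian matrices $(\chi(a)\overline{\chi(a')})_{a,a'\in S}$, averaged over all characters $\chi$, give the identity. By Carathéodory's theorem, there are at most $|S|^2+1$ characters and weights $p_\chi\ge0$ such that
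$$\sum_\chi p_\chi|\hat f(\chi)|^2=\|f\|_2^2\quad\text{for }f\in\mathbb R^S,\qquad\text{where }\hat f(\chi)=\sum_af_a\chi(a).$$
For $y\in\mathbb R^\Omega$, both $y$ and $T_u^*y=\check u*y$ lie in $\mathbb R^S$. Therefore
$$\|T_u^*y\|_2^2=\sum_\chi p_\chi|\hat u(\chi)|^2|\hat y(\chi)|^2\le\max_\chi|\hat u(\chi)|^2\,\|y\|_2^2,$$
where the maximum is over the chosen characters. Let $\mathcal T$ consist of $\pm\operatorname{Re}\chi$ and $\pm\operatorname{Im}\chi$ for these characters. ∎

### The potential

Let $\psi(r)=(1+r)\ln(1+r)-r$. For $b>0$ put
$$\Psi_b(u)=\sum_ab\,\psi(|u_a|/b),\qquad D_b(u,w)=\Psi_b(u)-\Psi_b(w)-\langle\nabla\Psi_b(w),u-w\rangle .$$
The Hessian of $\Psi_b$ is diagonal, with entries $1/(b+|u_a|)$. The bound $\psi(r)\le r\ln(1+r)$ and Jensen's inequality give, for nonzero $u\in\mathcal B$,
$$0\le\Psi_b(u)\le\|u\|_1\ln\Big(1+\frac1{b\|u\|_1}\Big)\le\sigma\ln\Big(1+\frac1{b\sigma}\Big).\tag{5}$$

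Suppose $b|A|\le\sigma$ and $w\in\mathcal B$. Call $\phi\in\mathbb R^G$ *tame at $(w,A)$* if
$$\sum_{a\in A}(b+|w_a|)e^{\phi_a^2/4}\le100\sigma .$$
Every $\phi\in[-1,1]^G$ is tame. By Markov's inequality, a random vector whose coordinates are standard Gaussian, not necessarily independent, is tame with probability at least $0.97$.

The next lemma is a variant of the weighted Pinsker inequality of Bolley and Villani [BV].

**Lemma 4.** If $u,w\in\mathcal B\cap\mathbb R^A$ and $\phi$ is tame at $(w,A)$, then $\langle\phi,u-w\rangle^2\le C\sigma D_b(u,w)$.

*Proof.* Write $D=D_b(u,w)$, $p_a=b+|w_a|$ and $d_a=|u_a-w_a|$. We may assume $D>0$. By Taylor's formula,
$$D\ge\sum_{a\in A}\int_0^{d_a}\frac{d_a-r}{p_a+r}\,dr=\sum_{a\in A}p_a\psi(d_a/p_a).$$
Young's inequality $r\tau\le\psi(r)+e^\tau-1-\tau$ then gives, for any $\tau_a\ge0$,
$$\sum_{a\in A}d_a\tau_a\le D+\sum_{a\in A}p_a(e^{\tau_a}-1-\tau_a).$$

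If $D\le\sigma$, take $\tau_a=\eta|\phi_a|$ with $\eta=\sqrt{D/\sigma}$. Since $e^{\tau_a}-1-\tau_a\le\eta^2e^{|\phi_a|}\le\eta^2e^{1+\phi_a^2/4}$, we obtain $\eta\sum d_a|\phi_a|\le CD$, as required.

If $D>\sigma$, take $\tau_a=\phi_a^2/4$ to get $\sum d_a\phi_a^2\le404D$. Now apply Cauchy–Schwarz and $\sum d_a\le2\sigma$. ∎

## 3. Weak greedy cuts

A *family* is a nonempty finite list of vectors, with repetitions allowed. For a family $U$ put
$$F_b(U)=\min_{\operatorname{conv}U}\Psi_b .$$
A subfamily $U'\subset U$ has *cost* $\ln(|U|/|U'|)$ and *gain* $F_b(U')-F_b(U)$. Both are nonnegative, and both add under successive passage to subfamilies.

For a real positive semidefinite $m\times m$ matrix $\rho$ of trace one, define the Hilbert seminorm $\|u\|_\rho=(\operatorname{tr}\rho W_u)^{1/2}$. It satisfies $\|u\|_\rho\le\|u\|_\Omega$ and $\|e_a\|_\rho=1$.

**Lemma 5.** Let $|A|\le2m^2$, $b|A|\le\sigma$ and $N\ge1$, and let $U$ be a family in $\mathcal B\cap\mathbb R^A$. Let $|\cdot|$ be either (a) $\|\cdot\|_\Omega$ or (b) $\|\cdot\|_\rho$. There is a subfamily $U'$ with
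$$\operatorname{diam}_{|\cdot|}(U')^2\le C\Big(\frac{\sigma\cdot\mathrm{gain}}N+\frac sm\Big).$$
Its cost is at most $CN\log m$ in case (a), and at most $CN\log\ell$ in case (b).

*Proof.* We may round $N$ up to an integer. Start with $U_0=U$. Given $U_i$, let $w_i$ minimize $\Psi_b$ on $\operatorname{conv}U_i$.

The numbers $|u-w_i|$, for $u\in U_i$, lie in $[0,2\sigma]$. Cover this interval by $[0,\sigma/\sqrt m]$ and $O(\log m)$ intervals of the form $(\lambda,2\lambda]$. Let $V\subset U_i$ be the largest resulting class. If it belongs to the first interval, stop and take $U'=V$. Otherwise let $(\lambda_i,2\lambda_i]$ be its interval.

We claim that some $\phi$, tame at $(w_i,A)$, satisfies
$$\langle\phi,u-w_i\rangle\ge\lambda_i/2\tag{6}$$
for at least a fraction $1/(40m^6)$ of $V$ in case (a), and at least a fraction $1/4$ in case (b).

In case (a) this follows from Lemma 3. In case (b), take a centered Gaussian vector $\phi$ with $\mathbb E\langle\phi,v\rangle^2=\|v\|_\rho^2$. For each $u\in V$, (6) holds with probability at least $0.3$, while tameness fails with probability at most $0.03$. Averaging over $u$ proves the claim.

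Let $U_{i+1}$ consist of the $u\in V$ satisfying (6). Its diameter is at most $4\lambda_i$. By convexity, $w_{i+1}$ also satisfies (6). Lemma 4 and the minimality of $w_i$ give
$$\lambda_i^2\le C\sigma D_b(w_{i+1},w_i)\le C\sigma\big(F_b(U_{i+1})-F_b(U_i)\big).$$
If the process runs for $N$ steps, take $U'=U_N$. Its squared diameter is at most $16\min_i\lambda_i^2\le C\sigma\cdot\mathrm{gain}/N$. Each step costs at most $C\log m$ in case (a), and at most $C\log\log m\le C\log\ell$ in case (b). ∎

## 4. From Hilbert norms to the operator norm

Suppose no translate of $\Gamma$ carries much of the mass of our vectors. We show that the operator norm can then be controlled at the lower cost of case (b).

We use the matrix Bernstein inequality in the following form [Tr, Corollary 6.2.1]. Let $Z$ be a random matrix with both dimensions at most $n$. Suppose $\|Z\|\le B$ and $\|\mathbb EZZ^*\|,\|\mathbb EZ^*Z\|\le V$. Then the mean $\bar Z$ of $d$ independent copies satisfies
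$$\mathbb E\|\bar Z-\mathbb EZ\|\le C\big(\sqrt{V\ell/d}+B\ell/d\big).\tag{7}$$

**Lemma 6.** Let $|A|\le2m^2$, $b=\sigma/(2m^2)$ and $K\ell\le t\le2m$. Let $U$ be a family in $\mathcal B\cap\mathbb R^A$ with $M(u)\le\sigma/K$ for all $u\in U$. There is a subfamily $U'$ of cost at most $Ct$ with
$$t\operatorname{diam}_\Omega(U')^2\le C(\sigma\log\ell\cdot\mathrm{gain}+s).$$

*Proof.* **Step 1: a crude bound.** Apply Lemma 5(a) with $N=t/\ell$. By (5), the gain is at most $C\sigma\ell$. At cost $Ct$, we may therefore assume
$$\operatorname{diam}_\Omega(U)^2\le\Lambda:=Cs\ell^2/t .$$

**Step 2: fixing the Gram matrices.** Put $R=\ell^3$. We claim that, for any subfamily $V\subset U$ and any $w\in V$, there is $V'\subset V$ of cost at most $Ct/R$ with
$$\|W_{u-w}-W_{u'-w}\|\le Cs/t\qquad(u,u'\in V').\tag{8}$$

Fix $u\in V$, and let $d=\lceil t/\ell^4\rceil\ge\ell^{11}$. Let $Y$ equal $\sigma\operatorname{sign}(u_a)e_a$ with probability $|u_a|/\sigma$, and $0$ with the remaining probability. Let $\bar Y,\bar Y'$ be independent means of $d$ independent copies of $Y$. Put $\zeta=\bar Y-u$ and $\zeta'=\bar Y'-u$.

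Applying (7) to $T_Y$ gives
$$\mathbb E\|\zeta\|_\Omega\le C\sigma\sqrt{\ell/d}\le C\sigma\ell^{5/2}t^{-1/2}.\tag{9}$$

Next, fix any vector $v$ and let $Z=T_YT_v^*$. Then $\|Z\|\le\sigma\|v\|_\Omega$. Using (4) for the second identity, we have
$$\mathbb EZ^*Z=\sigma T_v\Big(\sum_a|u_a|T_a^*T_a\Big)T_v^*,\qquad
\mathbb EZZ^*=\sigma T_{\check v}\Big(\sum_a|u_a|T_{-a}^*T_{-a}\Big)T_{\check v}^* .$$
By (2), both have norm at most $s\|v\|_\Omega^2/K$. Thus (7) gives
$$\mathbb E\|T_\zeta T_v^*\|\le C\sigma\|v\|_\Omega\Big(\sqrt{\frac{\ell}{dK}}+\frac\ell d\Big)\le C\sigma\ell^{-5/2}t^{-1/2}\|v\|_\Omega.\tag{10}$$

Now take $v=u-w$, for which $\|v\|_\Omega\le C\sigma\ell t^{-1/2}$ by Step 1. We have
$$T_{\bar Y-w}T_{\bar Y'-w}^*-W_v=T_\zeta T_v^*+T_{v+\zeta}T_{\zeta'}^* .$$
Apply (10) to the first term on the right. Apply it to the adjoint of the second term conditionally on $\zeta$, and then use (9). The right side has expected norm at most $Cs/t$.

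Hence every $W_{u-w}$ is within $Cs/t$ of a matrix of the form $T_{\bar Y-w}T_{\bar Y'-w}^*$. These matrices belong to a list, independent of $u$, of length at most $(2n+1)^{2d}\le e^{Ct/R}$. The pigeonhole principle proves (8).

**Step 3: multiplicative weights.** We perform $R$ rounds, producing matrices $H_1,\dots,H_R$. In round $i$ put
$$\rho_i=\frac{\exp(\Lambda^{-1}\sum_{j<i}H_j)}{\operatorname{tr}\exp(\Lambda^{-1}\sum_{j<i}H_j)} .$$
Apply Lemma 5(b) to the current family, with $\rho_i$ and $N=t/(R\log\ell)$. Call the gain $\gamma_i$. Pick $w_i$ in the resulting family and apply Step 2. Finally pick a surviving $u_i$ and put $H_i=W_{u_i-w_i}$.

Each round costs at most $Ct/R$. Moreover $0\preceq H_i\preceq\Lambda I$, and
$$\operatorname{tr}\rho_iH_i=\|u_i-w_i\|_{\rho_i}^2\le C(R\sigma\gamma_i\log\ell+s)/t .\tag{11}$$

We have $e^{H_i/\Lambda}\preceq I+2H_i/\Lambda$. By the Golden–Thompson inequality, round $i$ therefore multiplies $\operatorname{tr}\exp(\Lambda^{-1}\sum_jH_j)$ by at most $1+2\Lambda^{-1}\operatorname{tr}\rho_iH_i$. Taking logarithms,
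$$\Big\|\sum_iH_i\Big\|\le\Lambda\ln m+2\sum_i\operatorname{tr}\rho_iH_i.\tag{12}$$

If $u,u'$ survive all rounds, then (8) gives, for every $i$,
$$W_{u-u'}\preceq2W_{u-w_i}+2W_{u'-w_i}\preceq4H_i+(Cs/t)I.$$
Average over $i$ and use (11) and (12). Since $\Lambda\ln m/R\le Cs/t$, and $\sum\gamma_i$ is at most the total gain, the lemma follows. ∎

## 5. The chain

Take a $1/4$-net of the unit sphere on each support of size $s$. The union is a set $X$ of $s$-sparse unit vectors with $|X|\le(9n)^s$ and
$$\delta_s(\xi)\le2\max_{x\in X}\big|\|\Phi_\xi x\|_2^2-1\big|.\tag{13}$$
Let $J$ be the least positive integer with $2^J\ge s$. For $0\le k\le J$ put $t_k=2^k\ell$, so that $t_k\le2m$. From now on $b=\sigma/(2m^2)$.

For a sequence $z_0,\dots,z_J$ and an integer interval $I=(j,k]$, write $z_I=z_k-z_j$.

**Proposition 7.** To each $x\in X$ one can assign

- sets $\emptyset=A_0\subset\dots\subset A_J$ of size at most $2m^2$,
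- vectors $z_k\in\mathcal B\cap\mathbb R^{A_k}$ with $z_0=0$ and $z_J=x$,
- numbers $\alpha_k,\beta_k\ge0$, and a measure $\mu$ on $\{1,\dots,J\}$,

such that the following hold.

**(i)** As $x$ varies, $(A_i,z_i)_{i\le k}$ takes at most $e^{Ct_k}$ values.

**(ii)** For $j<k$ we have $\sqrt{t_j}\,\|z_k-z_j\|_\Omega\le\alpha_j+\beta_j$. Moreover $\sum_j\alpha_j\le C\sqrt{s\ell}$ and $\sum_j\beta_j^2\le CsL$.

**(iii)** The measure $\mu$ has total mass at most $C$ and gives each point mass at least $1/J$. For $I=(j,k]$,
$$\|z_I\|_2^2\le\mu(I),\qquad D_b(z_k1_{A_j},z_j)\le\sigma\mu(I)\log m,\qquad\|z_k1_{A_j^c}\|_1\le\sigma\mu(I).$$

*Proof.* **Step 1: greedy localization.** Set $x^0=x$. Choose $c_i$ with
$$\|x^{i-1}1_{\Gamma+c_i}\|_1=M(x^{i-1})=:\nu_i,$$
and obtain $x^i$ from $x^{i-1}$ by setting the coordinates in $\Gamma+c_i$ to zero. Then $\nu_i$ is nonincreasing, $\sum\nu_i\le\sigma$, and $x^i=0$ for $i\ge s$. For $k\ge1$ put
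$$A_k=\bigcup_{i\le\min(2^k,s)}(\Gamma+c_i),\qquad A_k'=\bigcup_{i\le\min(2^k,s,K)}(\Gamma+c_i),\qquad A_k''=A_k\setminus A_k' .$$
For $k=0$ let all three sets be empty. All three increase with $k$, and $|A_k|\le2sm\le2m^2$ and $|A_k'|\le2Km$. If $A_k''\ne\emptyset$, then $t_k\ge K\ell$ and $M(x1_{A_k''})\le\nu_{K+1}\le\sigma/K$.

By (3), $\|x^{2^i}-x^{2^{i+1}}\|_\Omega\le2^{i/2}\nu_{2^i}$. Since $x1_{A_k^c}=x^{2^k}$ for $k\ge1$,
$$\sum_{k=0}^J\sqrt{t_k}\,\|x1_{A_k^c}\|_\Omega\le\sigma\sqrt\ell+C\sqrt\ell\sum_{i\ge1}2^i\nu_{2^i}\le C\sqrt{s\ell}.\tag{14}$$

**Step 2: partitions.** We construct nested partitions $\mathcal P_k$ of $X$, starting with $\mathcal P_0=\{X\}$.

First split each cell of $\mathcal P_{k-1}$ according to $(c_i)_{i\le\min(2^k,s)}$. This creates at most $e^{t_k}$ pieces per cell. In each piece, do the following.

1. Apply Lemma 5(a) to the vectors $x1_{A_k'}$, with potential parameter $b'=\sigma/(2Km)$ and $N=t_k/\log m$.
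2. If $A_k''\ne\emptyset$, apply Lemma 6 with $t=t_k$ to the vectors $x1_{A_k''}$ for the surviving $x$.
3. Make the survivors a cell of $\mathcal P_k$, remove them, and repeat with the rest of the piece.

Each repetition removes at least a fraction $e^{-Ct_k}$ of what remains. So a piece yields at most $1+e^{Ct_k}\ln|X|$ cells. Since $\ln|X|\le e^{C\ell}$ and the $t_k$ grow geometrically, $|\mathcal P_k|\le e^{Ct_k}$.

Fix $x$. Let $V_k$ be its cell in $\mathcal P_k$, and write $V1_A$ for the family $(v1_A)_{v\in V}$. Put
$$f_k'=F_{b'}(V_k1_{A_k'}),\qquad f_k''=F_b(V_k1_{A_k''}),\qquad r_k=\operatorname{diam}_\Omega(V_k1_{A_k}).$$
The quantity $F_b(V1_A)$ cannot decrease when $V$ shrinks or $A$ grows, and the same holds for $b'$. Hence the two gains in the construction of $V_k$ are at most $f_k'-f_{k-1}'$ and $f_k''-f_{k-1}''$. Therefore
$$t_kr_k^2\le C\big[\sigma(f_k'-f_{k-1}')\log m+\sigma(f_k''-f_{k-1}'')\log\ell+s\big].$$
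By (5) and $K\le(m/s)^{14}$, we have $f_k'\le C\sigma\log(m/s)$ and $f_k''\le C\sigma\log m$. Also $J\le C\log m$ and $r_0=0$. Summing,
$$\sum_kt_kr_k^2\le CsL.\tag{15}$$
Finally, refine $\mathcal P_J$ into singletons. This preserves (15), and it preserves the cardinality bound because $|X|\le e^{Ct_J}$.

**Step 3: centers.** Let $z_k$ be the unique minimizer on $\operatorname{conv}(V_k1_{A_k})$ of
$$\Xi(u)=\|u\|_2^2+\frac{\|u\|_1}\sigma+\frac{\Psi_b(u)}{\sigma\log m}.$$
Then $z_0=0$ and $z_J=x$. Property (i) holds because $V_k$ determines $(A_i,z_i)_{i\le k}$.

We have $\|x-z_k\|_\Omega\le\|x1_{A_k^c}\|_\Omega+r_k$. So the first assertion of (ii) holds with
$$\alpha_j=\sqrt{t_j}\sum_{k\ge j}\|x1_{A_k^c}\|_\Omega,\qquad\beta_j=\sqrt{t_j}\sum_{k\ge j}r_k .$$
Since $\sqrt{t_j}=2^{-(k-j)/2}\sqrt{t_k}$, the rest of (ii) follows from (14), (15) and Young's convolution inequality.

For $j<k$, the vector $u=z_k1_{A_j}$ lies in $\operatorname{conv}(V_j1_{A_j})$. So the directional derivative of $\Xi$ at $z_j$ towards $u$ is nonnegative. Since $\Xi$ is a sum over coordinates and $\|\cdot\|_1$ is convex,
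$$\Xi(z_k)-\Xi(z_j)\ge\|u-z_j\|_2^2+\frac{D_b(u,z_j)}{\sigma\log m}+\Xi(z_k1_{A_j^c}).$$
By (5), $0\le\Xi\le C$ on $\mathcal B$. Thus (iii) holds with $\mu(\{k\})=\Xi(z_k)-\Xi(z_{k-1})+1/J$. ∎

## 6. The Gaussian estimate

Put
$$\varepsilon^2=\frac sm\big(\ell+L\log\log s\big).$$

**Proposition 8.** If $m\ge s\ell$ and $g$ is standard Gaussian, then $\mathbb E\delta_s(g)\le C(\varepsilon+\varepsilon^2)$.

*Proof.* Let $g'$ be an independent copy of $g$, and write $\Phi=\Phi_g$ and $\Phi'=\Phi_{g'}$. Let $\mathcal I$ range over all collections of disjoint intervals in $\{1,\dots,J\}$. Define
$$\Delta=\max_{x,\mathcal I}\Big|\sum_{I\in\mathcal I}\big(\|\Phi z_I\|_2^2-\|z_I\|_2^2\big)\Big|,\qquad
Q^2=\max_{x,\mathcal I}\sum_{I\in\mathcal I}\big(\|\Phi z_I\|_2^2+\|\Phi'z_I\|_2^2\big).$$
By (13), $\delta_s(g)\le2\Delta$. By (iii), $\mathbb EQ^2\le C+2\mathbb E\Delta$.

Write $B(I,H)=\langle\Phi z_I,\Phi'z_H\rangle$. Since $\mathbb E\|\Phi'z\|_2^2=\|z\|_2^2$, Jensen's inequality and the rotation $(g,g')\mapsto(g+g',g-g')/\sqrt2$ give
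$$\mathbb E\Delta\le2\,\mathbb E\max_{x,\mathcal I}\Big|\sum_{I\in\mathcal I}B(I,I)\Big|.\tag{16}$$

**Step 1: adjacent intervals.** We claim there is a random variable $\Theta\ge1$ with $\mathbb E\Theta^2\le C$ such that the following two bounds hold for all $x\in X$. First, for each $k$,
$$\sqrt m\,|B(\{k\},\{k\})|\le C\Theta(\alpha_{k-1}+\beta_{k-1})\|\Phi'z_{\{k\}}\|_2.\tag{17}$$
Second, for adjacent nonempty intervals $H=(i,j]$ and $I=(j,k]$,
$$\sqrt m\,|B(I,H)|\le C\Theta\Big(\sqrt{s\mu(I)\log m}+\sqrt{s\ell}\,\mu(I)+\alpha_j+\beta_j\Big)\|\Phi'z_H\|_2,\tag{18}$$
and likewise with $g$ and $g'$ exchanged.

Condition on $g'$. Then $\sqrt m\,B(\{k\},\{k\})$ is a centered Gaussian variable with standard deviation at most $\|z_{\{k\}}\|_\Omega\|\Phi'z_{\{k\}}\|_2$. By (i), there are at most $e^{Ct_k}$ such variables at level $k$.

For (18), assume $\Phi'z_H\ne0$. Put $y=\Phi'z_H/\|\Phi'z_H\|_2$ and $\phi(h)_a=\langle T_ah,y\rangle$. The coordinates of $\phi(g)$ are standard Gaussian. So the closed set
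$$\mathcal G=\{h:\ \phi(h)\text{ is tame at }(z_j,A_j),\ \|\phi(h)\|_\infty\le2\sqrt\ell\}$$
has Gaussian measure at least $1/2$. Gaussian isoperimetry gives $\mathbb P(\operatorname{dist}(g,\mathcal G)>r)\le e^{-r^2/2}$. The set $\mathcal G$ depends only on $i$ and on the chain up to level $j$. Hence there are at most $je^{Ct_j}$ such sets at level $j$.

Let $\Theta\ge1$ be the least number such that, for both orders of $g$ and $g'$,

- every such distance at level $j$ is at most $\Theta\sqrt{t_j}$, and
- every such Gaussian variable at level $k$ has modulus at most $\Theta\sqrt{t_k}$ times its standard deviation.

For $\tau\ge1$, a union bound gives $\mathbb P(\Theta>\tau)\le C\sum_{j\ge1}je^{Ct_j-\tau^2t_j/2}$. So $\mathbb E\Theta^2\le C$, and (17) follows from (ii).

To prove (18), choose $h\in\mathcal G$ with $\|g-h\|_2\le\Theta\sqrt{t_j}$. Then
$$|\langle T_{z_I}g,y\rangle|\le|\langle\phi(h),z_k1_{A_j}-z_j\rangle|+2\sqrt\ell\,\|z_k1_{A_j^c}\|_1+\Theta\sqrt{t_j}\,\|z_I\|_\Omega .$$
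Lemma 4, (iii) and (ii) now give (18).

**Step 2: bisection.** Fix $x$ and $\mathcal I$, and call the intervals of $\mathcal I$ generation $0$. Split each nonempty interval $I$ at a $\mu$-median $p=p(I)$, so that
$$I=I^-\cup\{p\}\cup I^+,\qquad\mu(I^\pm)\le\mu(I)/2,$$
with $I^-$ to the left of $p$ and $I^+$ to the right. The nonempty intervals $I^\pm$ form the next generation.

The intervals of generation $r$ are disjoint and satisfy $1/J\le\mu(I)\le C2^{-r}$. So the number of generations is $r_*\le C\log\log s$. Each index equals $p(I)$ for at most one $I$.

Let $E_I=B(I,I)-B(I^-,I^-)-B(I^+,I^+)$, with $z_\emptyset=0$. Then $\sum_{I\in\mathcal I}B(I,I)$ is the sum of $E_I$ over all generations. By bilinearity, $E_I$ is $B(\{p\},\{p\})$ plus the cross terms, in both orders, of the two adjacent pairs
$$(I^-,\{p\})\qquad\text{and}\qquad(I^-\cup\{p\},I^+).$$
Let $\theta_I$ be the largest of $\|\Phi z_H\|_2$ and $\|\Phi'z_H\|_2$ over intervals $H\subset I$. By (17) and (18),
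$$\sqrt m\,|E_I|\le C\Theta\theta_I\Big(\sqrt{s\mu(I)\log m}+\sqrt{s\ell}\,\mu(I)+\alpha_{p-1}+\alpha_p+\beta_{p-1}+\beta_p\Big).$$

Within generation $r$ we have
$$\sum_I\theta_I^2\le Q^2,\qquad\sum_I\mu(I)\le C,\qquad\sum_I\mu(I)^2\le C2^{-r}.$$
Apply Cauchy–Schwarz within each generation to the two terms containing $\mu$. For the $\alpha$ terms use $\theta_I\le Q$. For the $\beta$ terms apply Cauchy–Schwarz over all generations at once. This gives
$$\Big|\sum_{I\in\mathcal I}B(I,I)\Big|\le\frac{C\Theta Q}{\sqrt m}\Big(r_*\sqrt{s\log m}+\sqrt{s\ell}+\sqrt{r_*sL}\Big)\le C\Theta Q\varepsilon,$$
where the last step uses $r_*\le C\log\log s\le C\log(m/s)$.

By (16) and Cauchy–Schwarz, $\mathbb E\Delta\le C\varepsilon(1+\mathbb E\Delta)^{1/2}$. Since $\mathbb E\Delta$ is finite, $\mathbb E\Delta\le C(\varepsilon+\varepsilon^2)$. ∎

## 7. Proof of Theorem 1

Constants may now depend on $\kappa$. Write $C_1$ for the constant in (1).

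**The size of $\varepsilon$.** If $C_1$ is large, then $m\ge s\ell$. Put
$$a_1=\log(s/\delta),\qquad a_2=\log(\delta^{-1}\log s),\qquad r_0=C_1\delta^{-2}a_1a_2^2.$$
Then $m/s\ge r_0$, $\log\log s\le a_2\le a_1$, and $\log r_0\le Ca_2\log C_1$. The function $r\mapsto(\log s+\log r)(\log r)/r$ decreases for $r\ge e^2$. Hence
$$\varepsilon^2\le\frac{s\ell}m+\frac{a_2(\log s+\log r_0)\log r_0}{r_0}\le C\delta^2\,\frac{\log^2C_1}{C_1}.\tag{19}$$
In particular, we may assume $\varepsilon\le1$.

**Gaussian moments.** Let $1\le p\le m/s$. All suprema below are over $s$-sparse unit vectors. The function $Z(g)=\sup_x|\|\Phi_gx\|_2-1|$ is $\sqrt{s/m}$-Lipschitz and satisfies $Z\le\delta_s(g)\le2Z+Z^2$. Proposition 8 and Gaussian concentration give
$$\|\delta_s(g)\|_{L_p}\le C\big(\varepsilon+\sqrt{ps/m}\big).\tag{20}$$

**Subgaussian generators.** Split the quadratic form $\xi\mapsto\|\Phi_\xi x\|_2^2$ into its diagonal and off-diagonal parts. The diagonal part, minus $1$, equals
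$$\sum_ax_a^2\cdot\frac1m\sum_{\omega\in\Omega}(\xi_{\omega-a}^2-1).$$
By Bernstein's inequality and a union bound over $a$, the supremum of its modulus has $L_p$-norm at most $C\sqrt{(p+\ell)/m}$.

By decoupling [FR, Theorem 8.11], the corresponding norm for the off-diagonal part is at most
$$4\Big\|\sup_x|\langle\Phi_\xi x,\Phi_{\xi'}x\rangle|\Big\|_{L_p},$$
where $\xi'$ is an independent copy of $\xi$. Symmetrization and the contraction principle [LT, Lemmas 6.3 and 4.6] give $\|N(\xi)\|_{L_p}\le C\|N(g)\|_{L_p}$ for every seminorm $N$. Applying this conditionally twice replaces $\xi,\xi'$ by $g,g'$. Finally, polarization gives
$$2\sup_x|\langle\Phi_gx,\Phi_{g'}x\rangle|\le\delta_s\Big(\frac{g+g'}{\sqrt2}\Big)+\delta_s\Big(\frac{g-g'}{\sqrt2}\Big).$$
So (20) holds with $\xi$ in place of $g$.

Take $p=c\delta^2m/s$ with $c$ small, and then take $C_1$ large. Then $1\le p\le m/s$, and (19) gives $\|\delta_s(\xi)\|_{L_p}\le\delta/e$. Markov's inequality yields $\mathbb P(\delta_s(\xi)>\delta)\le e^{-p}$. ∎

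## 8. Proof of Theorem 2

We adapt the second-moment argument over subspaces from [BLLMR]. Write $m=2^D$ with $D$ large. Let $q$ be the largest integer with $2^q/q\le D/20$. Then $2^q\asymp D\log D$, so $m2^{-q}\le s$ if the constant in the theorem is large enough.

For characters $\chi$ of $\Omega$, the variables $\gamma_\chi=m^{-1/2}\sum_{\omega\in\Omega}\xi_\omega\chi(\omega)$ are independent standard Gaussians. Let $V$ be a $q$-dimensional subspace of $\widehat\Omega$, and let $x$ be the $\ell_2$-normalized indicator of $V^\perp\subset\Omega$. Then $x$ is $s$-sparse, and Parseval's identity gives
$$\|\Phi_\xi x\|_2^2=2^{-q}\sum_{\chi\in V}\gamma_\chi^2 .$$
Call $V$ *bad* if $|\gamma_\chi|\ge2$ for every nontrivial $\chi\in V$. A bad subspace gives $\|\Phi_\xi x\|_2^2\ge2$, and hence $\delta_s(\xi)\ge1$.

Let $N$ count the bad subspaces, and put $\pi=\mathbb P(|\gamma_\chi|\ge2)>2^{-5}$. For independent uniformly chosen $q$-dimensional subspaces $V,V'$,
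$$\frac{\mathbb EN^2}{(\mathbb EN)^2}=\mathbb E\,\pi^{1-|V\cap V'|}.$$
The space $V$ has at most $2^{jq}$ subspaces of dimension $j$, and each lies in $V'$ with probability at most $2^{j(q-D)}$. Since $2q\le D/4$ for large $D$,
$$\mathbb P\big(\dim(V\cap V')\ge j\big)\le2^{-3jD/4}.$$
For $1\le j\le q$ we have $2^j/j\le D/20$, so $\pi^{1-2^j}\le2^{jD/4}$. Therefore
$$\frac{\mathbb EN^2}{(\mathbb EN)^2}\le1+\sum_{j\ge1}2^{-jD/2}\longrightarrow1,$$
and $\mathbb P(N>0)\to1$. ∎
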